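\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\CZ}{\overline{CH}_{0}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\G}{\Gamma}

\begin{document}

\title{Stable rational equivalence of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bloch-Beilinson conjectures predict that a principally polarized abelian variety,
multiplied by sufficiently many elliptic curves, becomes rationally equivalent to
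a product of elliptic curves on a smooth projective model of the moduli space.
We prove this for Jacobians of every genus, for Prym varieties, for Kuga-Satake varieties of K3 surfaces,
and for all abelian sixfolds.
We deduce a Manin-Drinfeld theorem for the corresponding boundary points at every level,
and a codimension two Chow version of Borel's stability theorem along these loci.
\end{abstract}

\maketitle


\section{Introduction}\label{sec: intro}

Let $\A_{g}$ be the moduli space of complex principally polarized abelian varieties of dimension $g$.
Borel's stability theorem \cite{Bo} says that, in a fixed degree and for large $g$,
the rational cohomology of $\A_{g}$ consists of polynomials in the Chern classes $\lambda_{i}$ of the Hodge bundle.
It has a birational counterpart due to Weissauer \cite{We}:
a smooth projective model of $\A_{g}$ has no nonzero holomorphic $p$-form for $0<p<g$.
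The Bloch-Beilinson conjectures turn these facts into predictions about algebraic cycles.

This paper concerns the prediction for $0$-cycles.
We write $\CZ(\A_{g})$ for the rational Chow group of $0$-cycles of a smooth projective model of $\A_{g}$.
Every point $A$ of $\A_{g}$ has a class $[A]$ in this group (\S \ref{sec: models}).
Fix an elliptic curve $E$.
We call a subvariety $Z\subset \A_{h}$ \textit{stably trivial} if there exists $g\geq h$ such that
\begin{equation}\label{eqn: trivial}
[A\times E^{g-h}] = [E^{g}] \quad \textrm{in} \; \; \CZ(\A_{g})
\end{equation}
for all $A\in Z$.
The same then holds for every larger $g$.
The conjectures predict that $\A_{h}$ is stably trivial for every $h$.

When $Z$ is unirational and passes through $E^{h}$, there is nothing to prove.
This covers $\A_{h}$ for $h\leq 5$ (\cite{Cl}, \cite{Do}) and the Jacobian loci of small genus.
On the other hand, $\A_{6}$ is not uniruled \cite{DSS},
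and the moduli space $\M_{h}$ of curves is of general type for $h\geq 24$ \cite{EH}.
As far as we know, the question was open for these varieties.
The closest earlier results are those of Pandharipande and Schmitt \cite{PS}
on the moduli points of curves lying on rational surfaces and K3 surfaces,
and the theorem of Ma \cite{Ma} that the $0$-dimensional cusps of a Siegel modular variety
are rationally equivalent to each other up to torsion.

We prove three theorems.

\begin{theorem}[Jacobians]\label{thm: Jacobian}
Let $A$ be the Jacobian of a smooth projective curve of genus $h\geq 2$.
Then \eqref{eqn: trivial} holds for every $g\geq (h^{2}+7h+2)/2$.
\end{theorem}

\begin{theorem}[arbitrary level]\label{thm: level}
Let $0<h<g$, and let $z_{0}$ be a period matrix of some $A\in \A_{h}$ satisfying \eqref{eqn: trivial}.
Let $\G$ be a congruence subgroup of $\Sp_{2g}(\Q)$ and $X_{\G}$ the Satake compactification
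of its Siegel modular variety.
Then for every $\gamma\in \Sp_{2g}(\Q)$ the boundary point $\gamma z_{0}$
has the same class in $CH_{0}(X_{\G})_{\Q}$ as every $0$-dimensional cusp.
\end{theorem}

We say that an abelian variety $A$ is a \textit{virtual Jacobian} if
$A^{m}\times J$ is isogenous to $J'$ for some $m>0$ and some products of Jacobians $J, J'$.
The Prym variety of any finite covering of curves is an example.

\begin{theorem}[virtual Jacobians]\label{thm: virtual}
An irreducible subvariety $Z\subset \A_{h}$ is stably trivial in each of the following cases:
\begin{enumerate}
\item a general point of $Z$ is a virtual Jacobian;
\item $Z=\A_{6}$;
\item a general point of $Z$ is isogenous to the Kuga-Satake variety of a polarized K3 surface.
\end{enumerate}
\end{theorem}

The prediction is thus settled for the Jacobian and Prym loci in every genus and for $\A_{6}$.
We do not prove it for the whole of $\A_{h}$ when $h\geq 7$.

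The proofs join the given point to $E^{g}$ by a chain of curves running through the boundary in higher genus.
A nodal plane curve moves in a linear system to a rational curve;
linear systems are used in this way in \cite{PS}.
The main step for Theorem \ref{thm: Jacobian} is to show that creating a node does not change the class.
We check that this operation is idempotent.
It is also unipotent, by the nilpotence theorem of Voevodsky and Voisin, and so it is the identity.
For Theorem \ref{thm: level} we use the technique of Ma \cite{Ma}
of splitting off a modular curve and applying the Manin-Drinfeld theorem to it.
This also shows that the stable class of $A$ is an isogeny invariant.
Since these classes lie in a torsion-free multiplicative group,
we may cancel factors and extract roots, which leads to Theorem \ref{thm: virtual}.

After preliminaries in \S \ref{sec: models},
the three theorems are treated in \S \ref{sec: Jacobian}, \S \ref{sec: level} and \S \ref{sec: virtual}.
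In \S \ref{sec: codim 2} we apply them to cycles of codimension $2$.
For instance, the image of $CH^{2}(\A_{g})_{\Q}\to CH^{2}(\A_{6})_{\Q}$ is $\Q\lambda_{1}^{2}$ for large $g$.

From now on varieties are over $\C$, moduli spaces are coarse,
and Chow groups and cohomology groups have rational coefficients.
We write $\HH_{g}$ for the Siegel upper half space, $A_{z}$ for the abelian variety with period matrix $z$,
$\G_{g}(N)$ for the principal congruence subgroup of $\Sp_{2g}(\Z)$ of level $N$,
and $\A_{g}(N)=\G_{g}(N)\backslash \HH_{g}$.


\section{Zero-cycles on birational models}\label{sec: models}

By a \textit{model} of an irreducible variety $Y$ we mean a projective variety
with only finite quotient singularities which is birational to $Y$.
A resolution of a model has rationally chain connected fibers \cite{HM},
so it induces an isomorphism on $CH_{0}$.
Moreover, $CH_{0}$ is a birational invariant of smooth projective varieties (\cite{Fu} Example 16.1.11).
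Hence all models of $Y$ have the same group $CH_{0}$, which we denote by $\CZ(Y)$.
The space $\Mb_{g,n}$ of stable curves is a model of $\M_{g,n}$.
Every Siegel modular variety is an open set of a model, namely of a suitable toroidal compactification.
Thus the points of these spaces have well-defined classes.

A rational map $f\colon Y\dashrightarrow Y'$ between models, not necessarily dominant,
induces $f_{\ast}\colon \CZ(Y)\to \CZ(Y')$ through a resolution of its graph.
We have $f_{\ast}[y]=[f(y)]$ whenever $f$ is defined at $y$.
We will use the following standard facts about a model $Y$.

\begin{itemize}
\item[(P1)] $\CZ(Y)$ is spanned by the points of any dense open set of $Y$.
\item[(P2)] Let $u\colon B\to Y$ be a morphism from a smooth curve whose image meets the domain of $f$.
Then $f_{\ast}[u(b)]$ is the class of the value at $b$ of the extension of $f\circ u$.
(Lift a finite cover of $B$ to the resolved graph.)
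\item[(P3)] For a morphism $u\colon Z\to Y$ and $c\in \CZ(Y)$,
the set of $z\in Z$ with $[u(z)]=c$ is a countable union of Zariski closed sets.
\end{itemize}

We also need the nilpotence theorem of Voevodsky \cite{Voe} and Voisin \cite{Voi},
in the following form (for the bound, see \cite{Ki}).

\begin{itemize}
\item[(P4)] If $b, b'$ are points of a smooth projective curve $B$ of genus $h$, then
$([b]-[b'])^{\times n}=0$ in $CH_{0}(B^{n})$ for $n\geq 2h+1$.
\end{itemize}

Since $\A_{1}$ is a rational curve, the class $[A\times E]$ does not depend on the elliptic curve $E$.


\section{The case of Jacobians}\label{sec: Jacobian}

Here we establish Theorem \ref{thm: Jacobian}.
Fix $g$.
For $2\leq G\leq g$, the map $C\mapsto J(C)\times E^{g-G}$ is a rational map $\Mb_{G}\dashrightarrow \A_{g}$.
For a stable curve $D$ of genus $G$ we denote by
\begin{equation*}
\{ D \} \in \CZ(\A_{g})
\end{equation*}
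the pushforward of its moduli point.
The rational map is defined at curves of compact type,
so $\{ D \}=[J(D)\times E^{g-G}]$ for such $D$.

\subsection{Tails of genus $1$}

\begin{lemma}\label{lem: tail}
Let $(D, x)$ be a $1$-pointed stable curve of genus $G$ with $2\leq G<g$,
and let $D_{0}$ be the stable curve obtained by forgetting $x$.
If $D'$ is obtained by attaching a $1$-pointed stable curve of genus $1$ to $D$ at $x$,
then $\{ D' \}=\{ D_{0} \}$.
\end{lemma}

\begin{proof}
Each side defines a linear map $CH_{0}(\Mb_{G,1}\times \Mb_{1,1})\to \CZ(\A_{g})$.
On a point of $\M_{G,1}\times \M_{1,1}$ both maps take the value $[J(D)\times E^{g-G}]$.
They therefore agree by (P1).
\end{proof}

\subsection{Removing the nodes}

\begin{proposition}\label{prop: node}
Let $D$ be an irreducible nodal curve of arithmetic genus $G$ whose normalization $C$ has genus $h\geq 2$.
If $g\geq G+2h$, then $\{ D \}=\{ C \}$.
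\end{proposition}

For $0\leq \delta \leq g-h$, gluing $\delta$ pairs of points of $C$ defines a rational map
$(C\times C)^{\delta}\dashrightarrow \Mb_{h+\delta}$.
Pushforward by this map, followed by $\{ \: \cdot \: \}$, gives a linear map
\begin{equation*}
\Phi \colon CH_{0}((C\times C)^{\delta}) \to \CZ(\A_{g}).
\end{equation*}
It is invariant under permutations of the $\delta$ factors.
We use the same letter $\Phi$ for all $\delta$, and we write exterior products of $0$-cycles multiplicatively.
Let $p\ne q$ be points of $C$, and consider the points $b=(p, q)$ and $o=(p, p)$ of $C\times C$.

\begin{claim}\label{claim: idempotent}
For a $0$-cycle $w$ on a power of $C\times C$ we have
\begin{equation*}
\Phi(o\, w)=\Phi(w), \qquad \Phi(b^{2} w)=\Phi(b\, w),
\end{equation*}
whenever the left hand side is defined.
\end{claim}

\begin{proof}
By (P1) we may assume that $w$ is a point whose coordinates in $C$ are distinct from each other and from $p, q$.
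Let $C_{w}$ be the curve obtained from $C$ by gluing the pairs in $w$.

We compute $\Phi(o\, w)$ by (P2), approaching $o$ through the pairs $(p, p')$ with $p'\to p$.
The stable limit is $C_{w}$ with a nodal tail of genus $1$ attached at $p$.
Lemma \ref{lem: tail} now gives the first equality.

For the second equality we consider the morphism
\begin{equation*}
\proj^{1} \simeq \Mb_{0,4} \to \Mb_{G'}, \qquad G'=p_{a}(C_{w})+2,
\end{equation*}
which attaches the marked points $1, 2$ to $C_{w}$ at $p, q$ and glues the marked points $3, 4$ together.
The boundary point $(13|24)$ gives $C_{w}$ with one rational component at $p$ and one at $q$,
these two components meeting each other twice.
This curve is also the stable limit obtained by gluing $(p, q)$ and $(p', q')$ and letting $(p', q')\to (p, q)$.
Its class is thus $\Phi(b^{2}w)$ by (P2).
The boundary point $(12|34)$ gives $C_{w}$ with a rational bridge from $p$ to $q$
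which carries a nodal tail of genus $1$.
When the tail is removed the bridge is contracted,
so the class of this curve is $\Phi(b\, w)$ by Lemma \ref{lem: tail}.
The two boundary points are rationally equivalent on $\proj^{1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: node}]
Put $n=2h+1$.
Let $w$ be a point of $(C\times C)^{\delta}$ with $\delta \leq G-h-1$, so that $\delta+n\leq g-h$.
The points $b$ and $o$ lie on the curve $\{ p \}\times C$ of genus $h$,
hence $(b-o)^{n}=0$ by (P4).
Expanding and using Claim \ref{claim: idempotent}, we obtain
\begin{equation*}
0 = \sum_{k=0}^{n}(-1)^{n-k}\binom{n}{k}\Phi(b^{k}o^{n-k}w)
 = (-1)^{n}\bigl( \Phi(w)-\Phi(b\, w) \bigr).
\end{equation*}
If $b_{1}, \cdots, b_{G-h}$ are the pairs of points lying over the nodes of $D$,
we can therefore delete them one at a time from $\{ D \}=\Phi(b_{1}\cdots b_{G-h})$.
What remains is $\{ C \}$.
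\end{proof}

\subsection{Plane curves}

Let $C$ be a smooth projective curve of genus $h\geq 2$, and put $d=h+3$.
Then $C$ has a very ample divisor of degree $d$,
and a general projection maps it birationally onto a nodal plane curve $D$ of degree $d$
(\cite{Ha} IV.6.1 and IV.3.10).
The arithmetic genus of $D$ is $G=(h+1)(h+2)/2$.
The bound in Theorem \ref{thm: Jacobian} is exactly $g\geq G+2h$,
so Proposition \ref{prop: node} gives
\begin{equation*}
[J(C)\times E^{g-h}] = \{ D \}.
\end{equation*}

Every nodal plane curve of degree $d$ is stable, because its dualizing sheaf $\mathcal{O}(d-3)$ is ample.
These curves form an open set of a projective space, so they all have the same class.
In particular $\{ D \}=\{ D' \}$, where $D'$ is a general projection of the rational normal curve of degree $d$.

The curve $D'$ lies in the image of the gluing map $\Mb_{0,2G}\to \Mb_{G}$.
This image also contains a curve $D''$ consisting of $\proj^{1}$ with $G$ nodal tails of genus $1$.
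Since $\Mb_{0,2G}$ is smooth and rational, we have $\{ D' \}=\{ D'' \}$.
Finally we move each tail along $\Mb_{1,1}\simeq \proj^{1}$ to $E$.
The result is a curve of compact type with Jacobian $E^{G}$.
Hence $\{ D'' \}=[E^{g}]$, and Theorem \ref{thm: Jacobian} follows.


\section{Arbitrary level}\label{sec: level}

We turn to Theorem \ref{thm: level}.
Let $g\geq 2$ and write $Y_{\G}=\G\backslash \HH_{g}$.

\subsection{Hecke invariance}

Let $z\in \HH_{g-1}$ and $\gamma\in \Sp_{2g}(\Q)$.
The map
\begin{equation}\label{eqn: modular curve}
\HH_{1} \to Y_{\G}, \qquad
\tau \mapsto \gamma \begin{pmatrix} z & 0 \\ 0 & \tau \end{pmatrix},
\end{equation}
factors through a modular curve of some level $N$.
It extends to a morphism from the compactified curve $X(N)$ to any model of $Y_{\G}$.
By the Manin-Drinfeld theorem (\cite{Man}, \cite{Dr}), all cusps of $X(N)$ have the same class in $CH_{0}(X(N))$.
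We denote its image by
\begin{equation*}
\kappa_{\G}(z, \gamma) \in \CZ(Y_{\G}).
\end{equation*}
In other words, this is the class of the limit of \eqref{eqn: modular curve} as $\tau$ tends to any cusp.
For $\G=\Sp_{2g}(\Z)$ we have $\kappa_{\G}(z, 1)=[A_{z}\times E]$.

\begin{proposition}\label{prop: Hecke}
The class $\kappa_{\G}(z, \gamma)$ does not depend on $\gamma$.
\end{proposition}

\begin{proof}
Let $H$ be the set of $s\in \Sp_{2g}(\Q)$ such that
$\kappa_{\G}(z, \gamma s)=\kappa_{\G}(z, \gamma)$ for all $\gamma$.
This is a subgroup.
It contains the group $\SL_{2}(\Q)$ acting on the variable $\tau$,
because that group only permutes the cusps of $\HH_{1}$.

Let $U$ be the unipotent radical of the stabilizer of the standard boundary component $\HH_{g-1}$.
For $u\in U(\Q)$ we have
\begin{equation}\label{eqn: Heisenberg}
u \begin{pmatrix} z & 0 \\ 0 & \tau \end{pmatrix}
= \begin{pmatrix} z & v \\ {}^{t}v & \tau+c \end{pmatrix},
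\qquad v\in z\Q^{g-1}+\Q^{g-1}, \quad c\in \C,
\end{equation}
where $v$ and $c$ are independent of $\tau$.
Given $\gamma$, choose $N\geq 3$ with $\G_{g}(N)\subset \gamma^{-1}\G\gamma$,
so that $\gamma$ induces a morphism $\A_{g}(N)\to Y_{\G}$.
In a smooth projective toroidal compactification of $\A_{g}(N)$,
the fiber over the boundary point $z$ is the abelian variety
\begin{equation*}
F=\C^{g-1}/N(z\Z^{g-1}+\Z^{g-1}),
\end{equation*}
and \eqref{eqn: Heisenberg} tends to $v\in F$ as $\tau\to i\infty$ (see \cite{FC} Chapter IV).
The point $v$ is torsion.
Its class in the Pontryagin ring $CH_{0}(F)$ thus has finite order, and it is unipotent by (P4).
As this ring is a $\Q$-algebra, we get $[v]=[0]$.
Pushing forward to $\CZ(Y_{\G})$, we find $\kappa_{\G}(z, \gamma u)=\kappa_{\G}(z, \gamma)$.

So $H$ contains $U(\Q)$.
Conjugating by the Weyl element of $\SL_{2}(\Q)$, we see that it also contains the opposite group $U^{-}(\Q)$.
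These two groups generate a noncentral normal subgroup of $\Sp_{2g}(\Q)$, hence the whole group.
\end{proof}

We now write $\kappa_{\G}(z)$ for this class.

\subsection{Change of level}

\begin{lemma}\label{lem: level}
If $z, z'\in \HH_{g-1}$ satisfy $[A_{z}\times E]=[A_{z'}\times E]$,
then $\kappa_{\G}(z)=\kappa_{\G}(z')$ for every congruence subgroup $\G$.
\end{lemma}

\begin{proof}
The classes $\kappa_{\G}(z)$ are compatible with pushforward, so we may assume $\G=\G_{g}(N)$.
By Proposition \ref{prop: Hecke}, both classes are invariant under $\Sp_{2g}(\Z/N)$.
Pushforward identifies the invariant part of $\CZ(\A_{g}(N))$ with $\CZ(\A_{g})$,
as one sees by applying \cite{Fu} Example 1.7.6 to an equivariant smooth model.
The two classes have the same image by assumption.
\end{proof}

Let $z_{0}$ be as in Theorem \ref{thm: level}.
For $\tau, \tau'\in \HH_{1}$ consider the block diagonal matrices
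\begin{equation*}
z(\tau)={\rm diag}(z_{0}, \tau, \cdots, \tau), \qquad z'(\tau')={\rm diag}(\tau', \cdots, \tau')
\end{equation*}
in $\HH_{g-1}$.
They satisfy the assumption of Lemma \ref{lem: level} by \eqref{eqn: trivial}.
A resolution of $X_{\G}$ gives a map $\CZ(Y_{\G})\to CH_{0}(X_{\G})$
which sends $\kappa_{\G}(z, \gamma)$ to the class of the boundary point $\gamma z$.
Therefore
\begin{equation*}
[\gamma z(\tau)] = [\gamma' z'(\tau')] \quad \textrm{in} \; \; CH_{0}(X_{\G})
\end{equation*}
for all $\gamma, \gamma'\in \Sp_{2g}(\Q)$ and all $\tau, \tau'$.
Each side is parametrized by a modular curve, and by (P1) the equality extends to their cusps.
As $\tau, \tau'\to i\infty$, the first point tends to $\gamma z_{0}$ and the second to a $0$-dimensional cusp.
Every $0$-dimensional cusp occurs for a suitable $\gamma'$.
Theorem \ref{thm: level} is proved.


\section{Virtual Jacobians}\label{sec: virtual}

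It remains to prove Theorem \ref{thm: virtual}.
The product of abelian varieties makes
\begin{equation*}
R = \varinjlim_{g} \CZ(\A_{g})
\end{equation*}
a commutative $\Q$-algebra, the limit being taken along $A\mapsto A\times E$.
Let $\langle A \rangle\in R$ be the class of $A$.
Then $\langle A\times A' \rangle = \langle A \rangle \langle A' \rangle$,
and $\langle A \rangle =1$ means that \eqref{eqn: trivial} holds for some $g$.

For the theorem it is enough to prove $\langle A \rangle =1$ for all $A$ in a dense open set of $Z$.
Indeed, for each $g$ the points of $Z$ satisfying \eqref{eqn: trivial}
form a countable union of closed sets by (P3).
If all these sets together cover a dense open set, then one of them is $Z$.

\subsection{Isogeny invariance}

Let $R^{1}\subset R^{\times}$ be the group of elements $1+x$ with $x$ nilpotent.
The logarithm identifies it with a $\Q$-vector space, so it is torsion-free.

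\begin{proposition}\label{prop: isogeny}
The class $\langle A \rangle$ lies in $R^{1}$, and it depends only on
the isogeny class of the underlying unpolarized abelian variety.
\end{proposition}

\begin{proof}
Let $h=\dim A$.
Choose a smooth projective curve $B$ and a rational map $B\dashrightarrow \A_{h}$
taking the values $A$ and $E^{h}$ at points $b$ and $b'$.
The induced map $B^{n}\dashrightarrow \A_{nh}$ sends $([b]-[b'])^{\times n}$ to $(\langle A \rangle -1)^{n}$.
Thus $\langle A \rangle\in R^{1}$ by (P4).

Let $A'\in \A_{h}$ be isogenous to $A$.
We use the four squares argument of Zarhin's trick.
Identify the rational Hodge structures of $A$ and $A'$ with one space $V$.
The two polarizations are then related by $\psi'(x, y)=\psi(ax, y)$,
where $a\in {\rm End}(A)_{\Q}$ is Rosati symmetric with positive eigenvalues.
The algebra $\Q[a]$ is a product of totally real fields in which $a$ is totally positive,
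so $a$ is a sum of four squares in $\Q[a]$ by Siegel's theorem \cite{Si}.
Multiplication by the corresponding quaternion is a matrix $M\in M_{4}(\Q[a])$ with ${}^{t}MM=aI_{4}$.
It gives an isomorphism of polarized rational Hodge structures
\begin{equation*}
M \colon (V, \psi')^{\oplus 4} \to (V, \psi)^{\oplus 4}.
\end{equation*}
Hence $A^{4}$ and $(A')^{4}$ have period matrices $z$ and $\gamma_{0}z$ with $\gamma_{0}\in \Sp_{8h}(\Q)$.
We apply Proposition \ref{prop: Hecke} with $g=4h+1$, $\G=\Sp_{2g}(\Z)$ and $\gamma=\gamma_{0}\oplus {\rm id}$.
This gives $\langle A \rangle^{4}=\langle A' \rangle^{4}$,
and so $\langle A \rangle=\langle A' \rangle$ because $R^{1}$ is torsion-free.
\end{proof}

If $A^{m}\times J$ is isogenous to $J'$ with $J, J'$ products of Jacobians,
then $\langle A \rangle^{m}=1$ by Theorem \ref{thm: Jacobian} and Proposition \ref{prop: isogeny}.
Therefore $\langle A \rangle=1$, which proves the case (1).

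\subsection{Abelian sixfolds}

Let $W$ be the Weyl group of $E_{6}$ and $V$ its reflection representation over $\Q$.
The theorem of Alexeev, Donagi, Farkas, Izadi and Ortega \cite{ADFIO} states that
a general $A\in \A_{6}$ is the Prym-Tyurin variety of a covering $C\to \proj^{1}$ of degree $27$
with monodromy group $W$.
Here $W$ acts as on the $27$ lines of a cubic surface.
This permutation representation has irreducible summands of dimensions $1, 6, 20$,
and $A$ is the part of $J(C)$ belonging to the summand $V$.
In terms of the Galois closure $\tilde{C}$, this means that
\begin{equation*}
H^{1}(A) \simeq {\rm Hom}_{W}(V, H^{1}(\tilde{C}))
\end{equation*}
as Hodge structures.

By Artin's induction theorem there exist $m>0$ and subgroups $H_{i}, H_{j}'$ of $W$ such that
\begin{equation*}
V^{\oplus m}\oplus \bigoplus_{i}\Q[W/H_{i}] \simeq \bigoplus_{j}\Q[W/H_{j}'].
\end{equation*}
Applying ${\rm Hom}_{W}(\: \cdot \:, H^{1}(\tilde{C}))$, we see that
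$A^{m}\times \prod_{i}J(\tilde{C}/H_{i})$ is isogenous to $\prod_{j}J(\tilde{C}/H_{j}')$.
So the case (2) follows from the case (1).

\subsection{Kuga-Satake varieties}

We refer to \cite{Hu} Chapter 4 for the Kuga-Satake construction.
The primitive cohomology lattice of a polarized K3 surface of degree $2d$ is
\begin{equation*}
L_{2d}=U^{\oplus 2}\oplus E_{8}(-1)^{\oplus 2}\oplus \Z(-2d),
\end{equation*}
where $U$ now denotes the hyperbolic plane and $L(d)$ is the lattice $L$ with its form multiplied by $d$.
Over $\Q$ we have $U(d)\simeq U$ and $E_{8}(d)\simeq E_{8}$, hence $L_{2d}\simeq L_{2}(d)$.
Such a scaling changes neither the even Clifford algebra nor its Hodge structure.
By Proposition \ref{prop: isogeny} it therefore suffices to consider
the Kuga-Satake varieties $K_{x}$ of the points $x$ of the period domain $\mathcal{D}$ of $L_{2}$.

After an isogeny we may take this family to be principally polarized.
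It then defines a morphism $\Delta'\backslash \mathcal{D}\to \A_{h}$,
where $\Delta'$ is a normal subgroup of finite index $m$ in $\Delta={\rm SO}^{+}(L_{2})$.
The product $\prod_{\sigma\in \Delta/\Delta'}K_{\sigma x}$ descends to a morphism
\begin{equation*}
\Delta\backslash \mathcal{D} \to \A_{mh},
\end{equation*}
and each of its factors is isogenous to $K_{x}$.
The source is birational to the moduli space of plane sextics, so it is unirational.
It follows that $\langle K_{x} \rangle^{m}$, and hence $\langle K_{x} \rangle$, is independent of $x$.
When the positive definite plane attached to $x$ is rational,
$K_{x}$ is isogenous to a power of an elliptic curve.
Thus $\langle K_{x} \rangle=1$ for all $x$.
This settles the case (3), and with it Theorem \ref{thm: virtual}.


\section{Cycles of codimension two}\label{sec: codim 2}

The Chow version of Borel's theorem would say that, for $g$ large compared with $h$,
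the image of $CH^{\ast}(\A_{g})\to CH^{\ast}(\A_{h})$ consists of polynomials in the $\lambda_{i}$.
By the method of Bloch and Srinivas \cite{BS},
stable triviality implies this in codimension $2$.

\begin{proposition}\label{prop: codim 2}
Let $S$ be a smooth irreducible quasi-projective variety and
$\varphi\colon S\to \A_{h}$ a morphism whose image lies in a stably trivial subvariety.
Define $\varphi_{g}\colon S\to \A_{g}$ by $\varphi_{g}(s)=\varphi(s)\times E^{g-h}$.
Then for large $g$ we have
\begin{equation*}
\varphi_{g}^{\ast}CH^{2}(\A_{g}) = \Q\, \varphi^{\ast}\lambda_{1}^{2} \quad \textrm{in} \; \; CH^{2}(S).
\end{equation*}
\end{proposition}

\begin{proof}
Take $g$ so large that \eqref{eqn: trivial} holds on $\varphi(S)$ and that
$H^{3}(\A_{g})=0$ and $H^{4}(\A_{g})=\Q\lambda_{1}^{2}$ (\cite{Bo}).
It suffices to show that $\varphi_{g}^{\ast}\beta=0$
for every $\beta\in CH^{2}(\A_{g})$ with trivial cohomology class.
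Let $X$ be a smooth projective toroidal compactification of $\A_{g}(3)$
on which $Q=\Sp_{2g}(\Z/3)$ acts, and let $\pi\colon X\to X/Q$ be the quotient map.
Let $\tilde{B}$ be a resolution of the boundary divisor of $X$.

We first choose a good extension of $\pi^{\ast}\beta$ to a $Q$-invariant class $\alpha\in CH^{2}(X)$.
The cohomology class of any extension vanishes on $\A_{g}(3)$.
By \cite{De} Corollaire 8.2.8 and the semisimplicity of polarizable Hodge structures,
it is the Gysin image of a Hodge class in $H^{2}(\tilde{B})$, that is, of a divisor class.
Subtracting this divisor and averaging over $Q$, we make $\alpha$ homologically trivial.
Its Abel-Jacobi invariant, taken modulo torsion, then lies in the intermediate Jacobian of $H^{3}(X)^{Q}$.
Since $H^{3}(\A_{g})=0$, this Hodge structure is contained in the Gysin image of $H^{1}(\tilde{B})$.
Subtracting an element of ${\rm Pic}^{0}(\tilde{B})_{\Q}$ and averaging again,
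we make the Abel-Jacobi invariant of $\alpha$ vanish.

Let $\bar{S}$ be a smooth projective compactification of $S$ on which $\varphi_{g}$ extends to a morphism to $X/Q$.
Let $T$ be the pullback of its graph to $\bar{S}\times X$.
By \eqref{eqn: trivial} and (P1), the class $T_{\ast}[s]\in CH_{0}(X)$ is a constant $c$ independent of $s\in \bar{S}$.
The decomposition of \cite{BS} gives
\begin{equation*}
T = \bar{S}\times c + (\iota\times {\rm id})_{\ast}T',
\end{equation*}
where $\iota\colon \tilde{D}\to \bar{S}$ is a resolution of a divisor and $T'$ is a cycle on $\tilde{D}\times X$.
The first term annihilates $CH^{2}(X)$ for dimension reasons.
The class $(T')^{\ast}\alpha$ is a homologically trivial divisor class on $\tilde{D}$
with trivial Abel-Jacobi invariant, so it is zero.
Hence $T^{\ast}\alpha=0$.
The restriction of $T^{\ast}\alpha$ to $S$ is a nonzero multiple of $\varphi_{g}^{\ast}\beta$,
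and the assertion follows.
\end{proof}

By Theorems \ref{thm: Jacobian} and \ref{thm: virtual},
the proposition applies to the level $3$ covers of $\M_{h}$ and of $\A_{6}$.
Pullback to such a cover is injective.
For large $g$, every cycle of codimension $2$ on $\A_{g}$ therefore restricts
to a multiple of $\lambda_{1}^{2}$ on $\M_{h}$ and on $\A_{6}$.


\end{document}
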